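\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{defi}{Definition}[subsection]
\newtheorem{teo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{Lemma}[defi]{Lemma}
\newtheorem{obs}[defi]{Remark}
\newtheorem*{teo*}{Theorem}
\newtheorem{intteo}{Theorem}

\newcommand{\OX}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\oV}{\overline{V}{}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\triv}{\mathrm{triv}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\tr}{\operatorname{tr}}
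\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dlog}{\operatorname{dlog}}

\title[The Dunkl transform over finite fields]{$p$-adic Cherednik algebras and the Dunkl transform over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $W$ be a finite complex reflection group, realized over a finite field $\FF_q$ whose characteristic $p\geq 5$ does not divide $|W|$. We construct a Dunkl transform over $\FF_q$. It deforms the Fourier transform of the orbifold $V/W$, and its parameters are multiplicative characters. Its kernel is the trace of a Frobenius structure on the $p$-adic Dunkl kernel, and generalizes Kloosterman sums. We prove the Weil bound for this kernel, and an exact Plancherel Theorem for non-resonant parameters. The main tool is a Lefschetz trace formula for modules over $p$-adic Cherednik algebras.
\end{abstract}
\maketitle
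\tableofcontents

\section{Introduction}
Dunkl operators are commuting deformations of the partial derivatives on a vector space $V$ with an action of a reflection group $W$. They were discovered by C. Dunkl \cite{Du89}, and extended to complex reflection groups in \cite{DO}. Together with $W$ and the polynomial functions, they generate the rational Cherednik algebra of \cite{EG}. Their joint eigenfunction $E_k(x,y)$ is called the Dunkl kernel. It deforms the exponential $e^{\langle x,y\rangle}$, and Fourier analysis survives the deformation:
\begin{teo*}[\cite{Du92}, \cite{dJ}]
For a real reflection group and a multiplicity function $k\geq 0$, the integral operator with kernel $E_k(-ix,y)$ is a constant multiple of a unitary operator on $L^2(V,\prod|\alpha|^{2k_\alpha}dx)$.
\end{teo*}
In \cite{PV}, F. Pe\~na V\'azquez constructed $p$-adic Cherednik algebras on rigid analytic spaces, motivated by the ties between Cherednik algebras and arithmetic. That paper lays the analytic foundations, and leaves open what arithmetic information the new algebras contain. For $p$-adic differential equations, such information is extracted by means of a Frobenius structure and a trace formula. We will construct both for Cherednik algebras, and use them to prove the theorem above over a finite field.\bigskip

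The case $W=\{\pm1\}$ shows what to expect. Here the Dunkl kernel is made of Bessel functions. Since Dwork \cite{Dw74}, the Frobenius traces of the Bessel equation are known to be Kloosterman sums. For an additive character $\psi\neq1$ and multiplicative characters $\chi_1\neq\chi_2$ of $\FF_q$, put $\operatorname{Kl}(a)=q^{-1/2}\sum_{st=a}\chi_1(s)\chi_2(t)\psi(s+t)$. A calculation with Gauss sums gives:
\begin{equation}\label{eq Kl}
\sum_{b\in\FF_q^*}\operatorname{Kl}(ab)\overline{\operatorname{Kl}(a'b)}+\chi_1(a/a')+\chi_2(a/a')=q\,\delta_{a,a'}.
\end{equation}
Thus, orthogonality holds exactly once the origin is counted twice, once for each representation of its stabilizer. For a general $W$ there is no such calculation, and the sums themselves have to be constructed.\bigskip

Let $V$ be a free $\ZZ_q$-module of rank $n$, and $W\subset\operatorname{GL}(V)$ be a finite reflection group with $V^W=0$. We assume that $p\geq5$ and $p\nmid|W|$. Every complex reflection group of order prime to $p$ has such a realization for suitable $q$. Let $\oV$ be the reduction of $V$ modulo $p$. A parameter $k$ consists of numbers $k_{H,\chi}\in\ZZ_q$, indexed in a $W$-invariant way by a reflection hyperplane $H$ and a character $\chi$ of its pointwise stabilizer $W_H$. The differential equations of the Dunkl kernel $E_k(\pi x,y)$, where $\pi^{p-1}=-p$, form a connection $\KK_k$ of rank $|W|$ on $V\times V^*$. It has logarithmic poles along the hyperplanes, and is irregular at infinity.
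\begin{intteo}
For every $k$, the logarithmic Frobenius pullback of $\KK_k$ is isomorphic to $\KK_{pk}$ over a polydisc of radius greater than one.
\end{intteo}
\begin{proof}
See Theorem \ref{teo descent}.
\end{proof}
We call $k$ \emph{admissible} if $(q-1)k_{H,\chi}/|W_H|\in\ZZ$ for all $H$ and $\chi$. Raising the Teichm\"uller character to these integers gives a family of characters of $\FF_q^*$, and every $W$-invariant family arises in this way.
\begin{intteo}
Let $k$ be admissible. Then $\KK_k$ defines a geometrically irreducible overconvergent $F$-isocrystal of weight zero on $\oV^{\reg}/W\times\oV^{*\reg}/W$. Its Frobenius traces $\sK(x,y)$ are also those of a lisse $\ell$-adic sheaf, for every $\ell\neq p$. They are algebraic numbers, and satisfy the Weil bound $|\sK(x,y)|\leq|W|$.
\end{intteo}
\begin{proof}
See Theorem \ref{teo isocrystal}.
\end{proof}
The role of the condition $\chi_1\neq\chi_2$ is played by \emph{non-resonance} (Definition \ref{defi parameter}). It holds for $k=0$, and for all but a proportion $O(1/q)$ of the families of characters. As in (\ref{eq Kl}), singular points have to be counted several times. Frobenius permutes the irreducible representations of the stabilizer $W_x$ of a point $x\in(\oV/W)(\FF_q)$, and we let $\Lambda$ be the set of pairs $(x,\tau)$ such that $\tau\in\Irr(W_x)$ is fixed. A regular point appears exactly once. We define $\Lambda^*$ in the same way for $V^*$. The following is our main result:
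\begin{intteo}[Plancherel Theorem]\label{int Plancherel}
Let $k$ be admissible and non-resonant. Then $\sK(x,y)$ extends to a matrix $\sK$ indexed by $\Lambda\times\Lambda^*$, whose entries are Frobenius traces of weight zero on the local multiplicity spaces of $\KK_k$. The matrix $q^{-n/2}\sK$ is unitary.
\end{intteo}
\begin{proof}
See Proposition \ref{prop weights} and Theorem \ref{teo Plancherel}.
\end{proof}
We call $q^{-n/2}\sK$ the Dunkl transform over $\FF_q$. To evaluate the inner product of two of its rows, we need a trace formula which sees the singular points correctly. Let $M,N$ be vector bundles with an action of the Cherednik algebra, and let $J_x(N,M)$ be the space of homomorphisms $N\to M$ over the residue polydisc of $x$.
\begin{intteo}[Trace formula]
Let $k$ be admissible and non-resonant, and let $M,N$ be elementary Dunkl modules with Frobenius structures. Then their overconvergent $\Ext$ groups are finite-dimensional, and:
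\begin{equation*}
\sum_{x\in(\oV/W)(\FF_q)}\tr\bigl(\varphi_x\mid J_x(N,M)\bigr)=\sum_i(-1)^i\tr\bigl(q^n\varphi^{-1}\mid\Ext^i(M,N)\bigr).
\end{equation*}
\end{intteo}
\begin{proof}
See Theorem \ref{teo trace}.
\end{proof}

\subsection*{Future and related work}
For cyclic groups, $\KK_k$ is a hypergeometric equation of the type studied by Dwork \cite{Dw74} and Sperber \cite{Sp}. Kloosterman sheaves and Bessel isocrystals have been generalized to reductive groups in \cite{HNY}, \cite{XZ} and \cite{XY}. Those objects live on a curve and are built with the geometric Langlands correspondence. Ours live in dimension $2n$, and also exist for groups such as $H_4$ and $G_{34}$. Fourier analysis on finite reductive Lie algebras \cite{Spr} is another relative, in which the parameter is fixed by the root multiplicities.

The closest work on Dunkl connections in characteristic $p$ is that of Etingof and Varchenko \cite{EV1}, \cite{EV2}, who determine the spectrum of their $p$-curvature, including in the irregular case. Esnault and Groechenig \cite{EsG} construct Frobenius structures on rigid connections for large $p$. As noted in \cite{XY}, their method does not apply to irregular connections. We know of no earlier Dunkl transform over a finite field for general $W$, and of no trace formula for Cherednik algebras.

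Several of our arguments adapt known ideas. The gluing of logarithmic Frobenius lifts is standard in crystalline theory \cite{Ka}. Proposition \ref{prop shift} is a form of the shift operators of \cite{Op} and \cite{BC}. Lemma \ref{lemma eigenvector} is a $p$-adic version of the localization of Bezrukavnikov and Etingof \cite{BE}. Proposition \ref{prop local} is a transfer theorem in the style of Christol, proved with projectors as in \cite{KeSS}. The sheaf $\JJ$ is modeled on the constructible isocrystals of Le Stum \cite{LS}.

Three questions remain open. We do not prove a Plancherel Theorem at resonant parameters, where already (\ref{eq Kl}) has to be modified. We do not treat $p\leq3$, or primes dividing $|W|$. Finally, we define $\sK(x,y)$ as a Frobenius trace, and do not give a closed character sum for it.

\subsection*{Notation and Conventions}
We let $K$ be a finite extension of $\QQ_p$ containing $\ZZ_q=W(\FF_q)$ and $\pi$, and $R$ be its ring of integers. We enlarge $K$ whenever it is convenient. Frobenius maps are $K$-linear. Analytic spaces are Berkovich spaces, and $X_\rho\subset V^{\an}$ is the closed polydisc of radius $\rho\in p^{\QQ}$. Sheaves on subsets of $V^{\an}$ are obtained by topological restriction, so $\Gamma(X_\rho,\OX)$ consists of overconvergent functions. An element of $\overline{\QQ}_p$ has \emph{weight zero} if it is algebraic and all its complex conjugates have absolute value one. We fix an embedding of $\overline{\QQ}\subset\overline{\QQ}_p$ into $\mathbb{C}$.

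\section{Dunkl modules}
In this chapter we describe modules over the Cherednik algebra as logarithmic connections, introduce the connection $\KK_k$, and compare the parameters $k$ and $qk$.

\subsection{Reflection arrangements}\label{section arrangements}
For a reflection hyperplane $H$, put $e_H=|W_H|$. Let $\alpha_H\in V^*$ and $\alpha_H^\vee\in V$ span the lines on which $W_H$ acts non-trivially. We choose them so that $\alpha_H(\alpha_H^\vee)=1$, and $W$ permutes them up to roots of unity. Put $\delta=\prod\alpha_H$ and $\delta^\vee=\prod\alpha_H^\vee$. A \emph{flat} $L$ is an intersection of reflection hyperplanes. We let $W_L$ be its pointwise stabilizer, and $V=L\oplus L^\perp$ be the $W_L$-stable decomposition.

As $p\nmid|W|$, invariants under subgroups of $W$ commute with reduction modulo $p$. Hence, every family of the $\alpha_H$ spans a direct summand of $V^*$. In particular, $|x|=\max|\alpha_H(x)|$. Together with Steinberg's Theorem, this also shows that the stabilizer of a point of $\oV$ is $W_L$, for the smallest flat $L$ containing it.
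\begin{Lemma}\label{lemma reciprocal}
Let $f$ be a function on $L$ which is a polynomial of degree at most $j$ in the $1/\alpha_H$ with $H\not\supset L$, and let $\|f\|$ be its Gauss norm. If $r\leq1$, and $|\alpha_H(u)|\geq r$ for all $H\not\supset L$, then $|f(u)|\leq r^{-j}\|f\|$.
\end{Lemma}
\begin{proof}
We use the broken circuit basis (\emph{cf.} \cite{PS}). Order the forms $\alpha_H|_L$. Their circuits, that is, their minimal dependent subfamilies, are the same over $K$ and modulo $p$. Thus, the relation of a circuit has unit coefficients. Call a monomial in the $1/\alpha_H$ standard if its support does not contain a circuit with its least element removed. The relations rewrite any monomial as an integral combination of standard monomials of the same degree. It remains to see that standard monomials are linearly independent modulo $p$, for then $\|f\|$ is the largest absolute value of a coefficient of $f$.

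Take a relation, let $\alpha$ be the last form, and let $\alpha^{-d}$ be its most negative power in the relation. If $d=0$, delete $\alpha$. If $d>0$, no other form is proportional to $\alpha$. We then multiply by $\alpha^d$ and restrict to $\ker\alpha$, obtaining a relation among standard monomials in the remaining forms. We conclude by induction on the number of forms.
\end{proof}

\subsection{The Dunkl kernel as a connection}
\begin{defi}\label{defi parameter}
A parameter is a family of elements $k_H=\sum_sk_H(s)s\in\ZZ_q[W_H]$ with $wk_Hw^{-1}=k_{wH}$. We write $k_{H,\chi}=\chi(k_H)$. For a flat $L$, the central element $z_L=\sum_{H\supset L}k_H$ acts on $\tau\in\Irr(W_L)$ by a scalar $c_\tau$.
\begin{enumerate}[label=(\roman*)]
\item $k$ is admissible if $(q-1)k_{H,\chi}\in e_H\ZZ$ for all $H,\chi$.
\item $k$ is non-resonant if $c_\tau-c_{\tau'}\notin\ZZ\setminus\{0\}$ for all flats $L$ and all $\tau,\tau'\in\Irr(W_L)$.
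\end{enumerate}
\end{defi}
By integrality of central characters, $c_\tau$ is a linear form in the $k_{H,\chi}/e_H$ with integer coefficients. Hence, $c_\tau\in\frac1{q-1}\ZZ$ if $k$ is admissible. Resonance forces one of finitely many non-zero integral linear forms to take an integer value, which explains the proportion $O(1/q)$ in the introduction. For example, let $W$ be a real group with $N$ reflections $s_H$, and $k_H=\frac{b}{q-1}(1-s_H)$. Then $k$ is non-resonant as soon as $b$ has order greater than $2N$ in $\ZZ/(q-1)$.
\begin{defi}
A Dunkl module with parameter $k$ is a $W$-equivariant vector bundle $M$, with an equivariant flat connection $\nabla$ on $M[1/\delta]$, such that the operators:
\begin{equation*}
T_\xi=\nabla_\xi-\sum_H\frac{\alpha_H(\xi)}{\alpha_H}k_H,\qquad\xi\in V,
\end{equation*}
preserve $M$. We call $M$ elementary if $M=\OX\otimes M_0$ for a representation $M_0$ of $W$, and $\nabla=d+A+\sum_Hk_H|_{M_0}\dlog\alpha_H$, where $A$ is a matrix of constant $1$-forms of norm at most $|\pi|$ with respect to a $W$-stable lattice.
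\end{defi}
The $T_\xi$ commute on any equivariant flat connection on $V^{\reg}$ by \cite{DO}. For $\ell\in V^*$, a direct calculation gives:
\begin{equation}\label{eq commutator}
[T_\xi,\ell]\in\ell(\xi)+\sum_{s\neq1}\ZZ_q\,s.
\end{equation}
Thus, Dunkl modules are modules over the Cherednik algebra. On a closed polydisc the $T_\xi$ are bounded, so the action extends to the Fr\'echet completion of \cite{PV}. Equivalently, a Dunkl module is a logarithmic connection whose residue along $H$ is the action of $k_H$ on $M|_H$.

For $a\in K^*$, let $\KK_{k,a}=\OX_{V\times V^*}\otimes K[W]$, with $W\times W$ acting on $K[W]$ by $(g,h)w=gwh^{-1}$. Put $U_w=\langle x,wy\rangle$, and define:
\begin{equation}\label{eq kernel}
\nabla w=a\,dU_w\otimes w+\sum_H\dlog\alpha_H(x)\otimes k_Hw+\sum_H\dlog\alpha_H^\vee(y)\otimes wk_H.
\end{equation}
This connection is equivariant. To see that it is flat, note that the two sums are Knizhnik--Zamolodchikov forms, which are flat \cite{DO} and commute with each other. Their only off-diagonal entries go from $w$ to $sw$, for $1\neq s\in W_H$. As $U_{sw}-U_w$ is a multiple of $\alpha_H(x)\langle\alpha_H^\vee,wy\rangle$, these entries add up to $k_H(s)\dlog(U_{sw}-U_w)$. The wedge product of this form with $d(U_{sw}-U_w)$ vanishes, as required.

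Hence, $\KK_{k,a}$ is a Dunkl module for $W\times W$, with $T_\xi w=a\langle\xi,wy\rangle w$. Its parameter on $V^*$ is obtained from $k$ by $s\mapsto s^{-1}$, which preserves admissibility and non-resonance. The map $w\mapsto w^{-1}$ exchanges the roles of $V$ and $V^*$, and we will use this symmetry freely. We write $\KK_k=\KK_{k,\pi}$, or simply $\KK$. For $|x|,|y|\leq1$, its restrictions $\KK_y$ to $V\times\{y\}$ and ${}_x\KK$ to $\{x\}\times V^*$ are elementary.
\begin{Lemma}\label{lemma complex}
Let $M,N$ be Dunkl modules with the same parameter.
\begin{enumerate}[label=(\roman*)]
\item $C^\bullet(M,N)=(\sHom(M,N)\otimes\Omega^\bullet)^W$ is stable under $\nabla$.
\item If $M$ is the restriction of $\KK_{k,a}$ to $V\times\{y\}$, then evaluation at $1\in K[W]$ identifies $C^\bullet(M,N)$ with the Koszul complex of the operators $T_\xi-a\langle\xi,y\rangle$ on $N$. Over $V^{\reg}$, this holds for any equivariant flat connection $N$.
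\end{enumerate}
\end{Lemma}
\begin{proof}
The polar part of $\nabla f$ along $H$ is $\dlog\alpha_H\wedge[k_H,f]$. Write $f=f_1+d\alpha_H\wedge f_2$, according to $V=H\oplus H^\perp$. By invariance, the coefficients of $f_1|_H$ commute with $W_H$, so $[k_H,f_1]$ is divisible by $\alpha_H$. This shows $(i)$. For $(ii)$, invariance gives $f(g)=g\cdot f(1)$ for $g\in W$. Substitute this into (\ref{eq kernel}), and use that $d\alpha_H\wedge g\omega=d\alpha_H\wedge\omega$ for $g\in W_H$ and every constant form $\omega$.
\end{proof}
We write $\Ext^i_\rho(M,N)$ for the cohomology of $\Gamma(X_\rho,C^\bullet(M,N))$, and omit $\rho$ when $\rho=1$. The notation reflects that $C^\bullet(M,N)$ is obtained by mapping the Spencer resolution of $M$ over the Cherednik algebra into $N$.

\subsection{Shifting the parameter}
\begin{prop}\label{prop shift}
Let $k$ be admissible. There is a horizontal equivariant isomorphism $\KK_{qk}[1/\delta\delta^\vee]\cong\KK_k[1/\delta\delta^\vee]$.
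\end{prop}
\begin{proof}
Regard $\KK_k$ as a module $M$ on $V$ over the field $\mathcal F=K(V^*)$. We first modify it along the hyperplanes.

Fix $H$, put $\alpha=\alpha_H$, and let $\widehat M$ be the completion of $M$ at the generic point of $H$. The operator $\theta=\nabla_{\alpha\partial_\alpha}$ acts on $\alpha^j\widehat M/\alpha^{j+1}\widehat M$ semisimply, with eigenvalues $j+k_{H,\chi}$. Let $\theta_s$ be its semisimple part, and choose a complement $\bigoplus_\chi M_\chi$ to $\alpha\widehat M$, such that $W_H$ acts on $M_\chi$ by $\chi$, and $\theta_s$ by $k_{H,\chi}$. Let $\widehat M'$ be the lattice generated by the spaces $M'_\chi=\alpha^{(q-1)k_{H,\chi}}M_\chi$.

An operator on $\widehat M$ which commutes with $\alpha$ and $\theta_s$ sends $M_\chi$ into the sum of the $\alpha^jM_{\chi'}$ with $j=k_{H,\chi}-k_{H,\chi'}\geq0$. Hence, it sends $M'_\chi$ into the sum of the $\alpha^{qj}M'_{\chi'}$, and preserves $\widehat M'$. This applies to a change of complement, to the derivatives tangent to $H$, and to $\theta-\theta_s$, for which only $j>0$ occurs. By admissibility, $W_H$ acts on $M'_\chi$ by $\chi$. Thus, $\widehat M'$ is a canonical logarithmic lattice with residue $qk_H$. These lattices cut out a finitely generated $\mathcal F[V]$-module $0\neq M'\subset M[1/\delta]$. It is stable under $W$ and under the Dunkl operators $T'_\xi$ formed with the parameter $qk$.

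Grade $M[1/\delta]$ by the degree in $x$. Then $T'_\xi$ is the sum of $\pi\diag\langle\xi,wy\rangle$ and an operator of degree $-1$. The elements of $M'$ of bounded degree form a finite-dimensional space, so the $T'_\xi$ have a joint eigenvector $v\in M'$. After translating by $W$, its eigenvalue is $\pi y$. The top term of any such $v$ has the form $g\otimes1$. By Lemma \ref{lemma complex}, $v$ defines a $(W\times1)$-equivariant map $\Psi:\KK_{qk}\to M[1/\delta]$, horizontal in $x$. The top term of $\Psi$ is diagonal, so $\det\Psi\neq0$.

Put $m_H=(q-1)k_H(1)=(q-1)e_H^{-1}\sum_\chi k_{H,\chi}\in\ZZ$. In the $(1,1)$ entry of $\nabla\Psi$, the part arising from the top term of $\Psi$ is:
\begin{equation}\label{eq top}
dg-g\sum_Hm_H\dlog\bigl(\alpha_H(x)\alpha_H^\vee(y)\bigr).
\end{equation}
Its $x$-component vanishes, which determines $g$ up to $\mathcal F^*$. Hence, the eigenspace is a line, and we may take $g=\prod(\alpha_H\alpha_H^\vee)^{m_H}$. The derivatives of $\Psi$ in $y$ are again equivariant and horizontal in $x$, so they are $\mathcal F$-multiples of $\Psi$. By (\ref{eq top}), they vanish. As $g$ is invariant under the diagonal action of $W$, uniqueness shows that $\Psi$ is $(W\times W)$-equivariant. Finally, $\Psi$ and $\Psi^{-1}$ are rational and horizontal, so they have no poles on the regular locus.
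\end{proof}

\section{Frobenius structures}
A lift of Frobenius on $V$ cannot, in general, raise all the $\alpha_H$ to the $p$-th power. Such lifts do exist locally on the wonderful model of the arrangement. In this chapter we use them to define a Frobenius pullback, and calculate it for the Dunkl kernel.

\subsection{The logarithmic Frobenius pullback}\label{section pullback}
Let $\beta:Y\to V$ be obtained by blowing up the origin, and then the strict transforms of the flats in order of increasing dimension \cite{DCP}. By Section \ref{section arrangements}, the centers are smooth over $\ZZ_q$, and the preimage of $\{\delta=0\}$ is a relative normal crossings divisor. Thus, $R\beta_*\OX=\OX$, also after base change.

The scheme $Y$ is the total space of a line bundle. We cover it by trivializing affine charts with \'etale coordinates $\zeta_1,\dots,\zeta_n$, where $\zeta_1$ is the fiber coordinate and the others come from the base. We arrange that each $\zeta_j$ is a unit or an equation of a boundary component, and that each $\alpha_H$ is a unit times a monomial. For a power $Q$ of $p$, let $V^{(Q)}$ be the corresponding Frobenius twist of $V$, so $V^{(q)}=V$. On the formal completion of a chart, $\zeta_j\mapsto\zeta_j^Q$ defines a lift $\phi$ of the relative Frobenius. It is homogeneous of degree $Q$, and satisfies $\phi^*\alpha_H\in\alpha_H^Q(1+p\OX)$.

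A Dunkl module $M$ on $V^{(Q)}$ pulls back to a logarithmic connection on $Y^{(Q)}$. Its pullbacks along two local lifts are identified by the Taylor series (\emph{cf.} \cite[Section 6]{Ka}):
\begin{equation}\label{eq Taylor}
\tilde\phi^*m\longmapsto\sum_\nu\Bigl(\frac{\tilde\phi^*\zeta}{\phi^*\zeta}-1\Bigr)^\nu\phi^*\Bigl(\prod_j\binom{\nabla_{\zeta_j\partial_j}}{\nu_j}m\Bigr).
\end{equation}
These series converge if the matrices of the $\nabla_{\zeta_j\partial_j}$ have norm at most one, as happens for elementary modules on polydiscs of radius close to one. The $\phi^*M$ then glue to an equivariant logarithmic connection $F_Q^\sharp M$ on $\beta^{-1}X_\rho$, for some $\rho>1$. On $V\times V^*$ we use the product of the two models, and this defines $F_Q^\sharp\KK$. We omit $\beta^*$ from the notation.

Taylor isomorphisms commute with pullbacks and with horizontal maps. Hence, $F^\sharp_{QQ'}=F^\sharp_QF^\sharp_{Q'}$, and $F_Q^\sharp$ is functorial for horizontal maps with poles along $\delta=0$. There is also a description without charts. For a regular classical point $x\in X_\rho$, consider the polydisc:
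\begin{equation*}
B_Q(x)=\{x'\ :\ |\alpha_H(x')-\alpha_H(x)^Q|\leq|\pi|^2|\alpha_H(x)|^Q\text{ for all }H\}.
\end{equation*}
It contains every $\phi(x)$. The connection is integral on a concentric polydisc which is larger by a factor exceeding $|\pi|^{-1}$, so it is trivial on $B_Q(x)$. The fiber of $F_Q^\sharp M$ at $x$ is the space of horizontal sections of $M$ on $B_Q(x)$.
\begin{defi}
A Frobenius structure on $M$ is a horizontal equivariant isomorphism $\Phi:F_q^\sharp M[1/\delta]\to M[1/\delta]$ over $\beta^{-1}X_\rho$, for some $\rho>1$.
\end{defi}
By averaging, we fix a $W$-equivariant polynomial lift $F:V\to V$ of the $q$-power Frobenius, homogeneous of degree $q$. On a strict neighborhood of the tube of $\oV^{\reg}$ we have $F(x)\in B_q(x)$, and so $F_q^\sharp M=F^*M$. Thus, a Frobenius structure makes $M$ an overconvergent $F$-isocrystal on $\oV^{\reg}/W$ (see (I1) below).

\subsection{An irreducibility criterion}
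Let $\mathcal F$ be the completion of $K(V^*)$ for the Gauss norm, and let $S_\rho$ be the affinoid $\mathcal F$-algebra of $\{x:|\alpha_H(x)|=\rho\text{ for all }H\}$. Choose $\xi\in V\otimes R$ with regular reduction. The elements $b_w=\langle\xi,wy\rangle\in\mathcal F$ have distinct reductions.
\begin{Lemma}\label{lemma irreducible}
Assume that $\rho|a|>|\pi|$, and that $P=\prod_w(a^{-1}\nabla_\xi-b_w)$ has spectral radius less than one on $S_\rho\otimes\KK_{k,a}$. Then every non-zero $S_\rho$-submodule $M$ which is stable under $\nabla_\xi$ and $1\times W$ has rank $|W|$.
\end{Lemma}
\begin{proof}
Put $D=a^{-1}\nabla_\xi$, and let $r<1$ exceed the spectral radius of $P$. The affinoid algebra of $\{z:|\prod(z-b_w)|\leq r\}$ acts on the Banach space $M$, with $z$ acting as $D$. This affinoid is a disjoint union of discs, so $M=\bigoplus_wM_w$, where:
\begin{equation*}
M_w=\{v\in M\ :\ \limsup\|(D-b_w)^jv\|^{1/j}<1\}.
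\end{equation*}
On $S_\rho$, the derivation $a^{-1}\partial_\xi$ has spectral radius at most $|\pi|/\rho|a|<1$. By the Leibniz rule, the $M_w$ are submodules. They are permuted transitively by $1\times W$, so all of them are non-zero.
\end{proof}

\subsection{Frobenius descent for the Dunkl kernel}
\begin{teo}\label{teo descent}
There is a $\rho>1$ with the following property. For every parameter $k$, let $\KK'_k$ be the Dunkl kernel of $V^{(p)}$. Then there is a horizontal equivariant isomorphism $F_p^\sharp\KK'_k\cong\KK_{pk}$ over the polydisc $|x|,|y|\leq\rho$.
\end{teo}
Put $\mu=1/p(p-1)$. As $p\geq5$, we have $3\mu<(p-1)/p^2$. Hence, there are rational numbers $\gamma,\lambda$ such that:
\begin{equation}\label{eq constants}
\gamma>\mu,\qquad\lambda-2\gamma>\mu,\qquad\lambda<(p-1)/p^2.
\end{equation}
Choose $s,t\in K$ with $r:=|s|=p^{-\gamma}$ and $|t|^2=p^\lambda$, and put $a=\pi t^2$, $a'=\pi t^{2p}$. The local lifts are homogeneous, so the substitution $(x,y)\mapsto(tx,ty)$ turns the two sides of the theorem into $F_p^\sharp\KK'_{k,a'}$ and $\KK_{pk,a}$. As $r|t|>1$, it is enough to identify these over $|x|,|y|\leq r$. We start by comparing them modulo $p$.
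\begin{Lemma}\label{lemma congruence}
$F_p^\sharp\KK'_{k,a'}$ is defined over the closed unit polydisc. It is the pullback of the equivariant module $N=R\langle x,y\rangle\otimes R[W]$, with a connection $\nabla_{pk,a}+p\eta$. Here $\nabla_{pk,a}$ is the connection of $\KK_{pk,a}$, and $\eta$ is a matrix of integral $1$-forms without poles.
\end{Lemma}
\begin{proof}
By (\ref{eq constants}) we have $1<|a'|<|\pi/p|$. The operators $\nabla_{\zeta_j\partial_j}$ have norm at most $|a'|$, and differ from those for $k=0$ by operators of norm at most one. Hence, the terms of order $m\geq1$ of (\ref{eq Taylor}) for $k$ and for $0$ differ by at most:
\begin{equation*}
|p|^m|a'|^{m-1}/|m!|\leq|p|\cdot|pa'/\pi|^{m-1}.
\end{equation*}
For $k=0$ the series is $\diag\exp(a'(\tilde\phi^*U_w-\phi^*U_w))$, which is integral and invertible. Thus, all the series converge, and modulo $p$ they do not depend on $k$. The logarithmic forms $\phi^*\dlog\alpha_H$ and $\phi^*\dlog\alpha_H^\vee$ are divisible by $p$. We obtain an equivariant logarithmic connection $N_k$ on the formal model, with $N_k/p=N_0/p$.

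Dwork's series $\exp\pi(z-z^p)$ converges and is a $1$-unit for $|z|<p^{(p-1)/p^2}$, by \cite[Section 4]{Dw62}. Hence, the following functions are integral units:
\begin{equation*}
\exp(a'\phi^*U_w-aU_w):=\exp\pi\bigl((t^2U_w)^p-t^2U_w\bigr)\cdot\exp\bigl(a'(\phi^*U_w-U_w^p)\bigr).
\end{equation*}
They glue to an isomorphism $N_0\cong\KK_{0,a}$, so $N_k/p\cong\KK_{pk,a}/p$. As $H^1(\OX/p)=0$ on the model, the section $1\in R[W]$ lifts to a global section of $N_k$. Averaging makes the lift invariant under the diagonal subgroup of $W\times W$, and its translates form an equivariant basis. In this basis the connection is $\nabla_{pk,a}+p\eta$, with $\eta$ integral and logarithmic.

At a point lying on only one hyperplane $H$, we may calculate $N_k$ with a $W_H$-equivariant lift such that $\phi^*\alpha_H=\alpha_H^p$. Thus, its residue is the action of $pk_H$, and $\eta$ has no pole there. The same holds on $V^*$. Hence, $\eta$ is regular away from a subset of codimension two in the special fiber of $V\times V^*$, and therefore everywhere.
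\end{proof}
Substitute $y\mapsto sy$, and put $a_1=as$, $B=R\langle y,1/\delta^\vee\rangle$. On $B\langle x\rangle\otimes R[W]$ we have the Gauss norms $\|\cdot\|_r\leq\|\cdot\|_1$ for the radii $r$ and $1$ in $x$. Let $N_r$ be the Banach $B_K$-module obtained by completing for $\|\cdot\|_r$. Let $\xi_i$ be a basis of $V$ with coordinates $x_i$, and put $y_i=\langle\xi_i,y\rangle$. We let $T_i$ be the Dunkl operators of $N$, and $D_i=T_i-a_1y_i$.
\begin{Lemma}\label{lemma eigenvector}
The joint kernel of the $D_i$ on $N_r$ is $B_Kv$, for a vector $v$ which satisfies $\|v-1\|_r<1$.
\end{Lemma}
\begin{proof}
The $T_i$ are integral, lower the degree in $x$ by at most one, and are congruent to $\partial_i+a_1\diag\langle\xi_i,wy\rangle$ modulo $p$. As $\partial_i^p$ is divisible by $p$, the operators $Z_i=(T_i/a_1)^p$ satisfy:
\begin{equation*}
\|Z_i-\diag\langle\xi_i,wy\rangle^p\|_1\leq\varepsilon:=|p/a_1^p|=p^{-p(\lambda-\gamma-\mu)}<r^p.
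\end{equation*}
This difference lowers the degree by at most $p$, so its norm for $\|\cdot\|_r$ is at most $\varepsilon r^{-p}<1$.

The points $(\langle\xi_i,wy\rangle^p)_i$, for $w\in W$, are disjoint sections of affine space over $B$. Choose a polynomial $e_0$ over $B$ which is $1$ on the section $w=1$, and $0$ on the others. Starting from $e_0(Z)$, the iteration $e\mapsto3e^2-2e^3$ converges in both norms to an idempotent $e$ which commutes with the $T_i$. Its distance to the projection onto the coordinate $w=1$ is at most $\varepsilon$ for $\|\cdot\|_1$, and less than one for $\|\cdot\|_r$. For $1\neq g\in W$, the idempotents $e$ and $geg^{-1}$ commute and their product has norm less than one. Hence, $ege=0$. By (\ref{eq commutator}), the operators $\tilde x_j=ex_je$ satisfy the relations of the Weyl algebra with the $D_i$:
\begin{equation*}
[D_i,\tilde x_j]=\delta_{ij}e,\qquad\|\tilde x_j\|_r\leq r.
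\end{equation*}
We do not need the $\tilde x_j$ to commute, and write $\tilde x^\nu$ for ordered monomials.

Modulo $p$ we have $D_i^p\equiv a_1^p\diag\langle\xi_i,wy-y\rangle^p$, whose entry at $w=1$ vanishes. Thus, $\|D_i^pe\|_1\leq|p|$. As $\operatorname{ord}_p(m!)\leq\lfloor m/p\rfloor+\mu m$, we get $\|D^\nu e/\nu!\|_1\leq p^{\mu|\nu|}$. Since $rp^\mu<1$, the series:
\begin{equation*}
v=\sum_\nu\frac{(-1)^{|\nu|}}{\nu!}\,\tilde x^\nu D^\nu e(1)
\end{equation*}
converges in $N_r$, and $\|v-1\|_r<1$. The commutation relations give $D_iv=0$.

Conversely, $Z_i$ acts on the joint kernel by $y_i^p$, so the kernel is contained in $eN_r$. There is a $c<1$ with $\|\tilde x^\nu v-x^\nu\otimes1\|_r\leq cr^{|\nu|}$ for all $\nu$. Hence, the $\tilde x^\nu v$ form an orthogonal basis of $eN_r$ over $B_K$. The $D_i$ act on this basis as partial derivatives, so their joint kernel is $B_Kv$.
\end{proof}
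\begin{proof}[Proof of Theorem \ref{teo descent}]
The form $p\tr\eta$ is closed and invariant. Let $f$ be its primitive with $f(0)=0$. On $|x|,|y|\leq r$, the term of degree $m$ of $f$ has valuation at least $1-\operatorname{ord}_p(m)+\gamma m$. This exceeds $1/(p-1)$ because $\gamma>\mu$. Thus, $\exp(-f)$ is an invariant $1$-unit on this polydisc.

We undo the substitution $y\mapsto sy$. By Lemmas \ref{lemma complex} and \ref{lemma eigenvector}, there is a $(W\times1)$-equivariant map $\Psi:\KK_{pk,a}\to N$ with $\|\Psi-1\|<1$, horizontal in $x$, over the domain:
\begin{equation*}
\{|x|\leq r\}\times\{|\alpha_H^\vee(y)|=r\text{ for all }H\}.
\end{equation*}
All equivariant maps which are horizontal in $x$ are multiples of $\Psi$ by functions of $y$. The function $\exp(f)\det\Psi$ is a $1$-unit which only depends on $y$. As $p\nmid|W|$, there is a unique way of rescaling $\Psi$ by a $1$-unit so that $\det\Psi=\exp(-f)$. By uniqueness, $\Psi$ is now $(W\times W)$-equivariant. Its derivative in $y$ is $\omega\Psi$ for a scalar $1$-form $\omega$, and taking traces gives $|W|\omega=\dlog\det\Psi+p\tr\eta=0$. Hence, $\Psi$ is horizontal.

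Exchanging $x$ and $y$, we obtain a map $\Psi'$ with the same properties over the domain $\{|\alpha_H(x)|=r\}\times\{|y|\leq r\}$. Rescale both variables by $s$, and put $a_2=as^2$. On the overlap, $\Theta=\Psi^{-1}\Psi'$ is a horizontal equivariant automorphism of $\KK_{pk,a_2}$. By (\ref{eq constants}), we have $|a_2^p|>|p|$ and $|a_2|>|\pi|$. On $S_1\otimes\KK_{pk,a_2}$ we have $\nabla_\xi\equiv\partial_\xi+a_2\diag(b_w)$ modulo $p$. Raising to the $p$-th power gives $\|P^p\|\leq|p/a_2^p|<1$, so Lemma \ref{lemma irreducible} applies. The characteristic polynomial of $\Theta$ is constant, and the lemma shows that an eigenspace of $\Theta$ has full rank. Thus, $\Theta$ is a scalar. It is a $1$-unit and has determinant one, so $\Theta=1$.

In the rescaled variables, $\Psi$ and $\Psi'$ are invertible integral matrices on the formal open subsets $\{\delta^\vee\neq0\}$ and $\{\delta\neq0\}$, which agree on the overlap. The complement of the union has codimension two in the special fiber. Hence, they extend to an isomorphism over the whole polydisc.
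\end{proof}

\subsection{The Dunkl isocrystal}
We recall the results on overconvergent $F$-isocrystals that we need. Let $U$ be a smooth geometrically connected variety of dimension $d$ over $\FF_q$, and $\mathcal E$ be an overconvergent $F$-isocrystal on $U$.
\begin{enumerate}[label=(I\arabic*)]
\item A flat connection on a strict neighborhood which is isomorphic to its Frobenius pullback is overconvergent \cite[2.5.7]{Be}.
\item The spaces $H^i_{\mathrm{rig}}(U,\mathcal E^\vee)$ are finite-dimensional, $\varphi$ acts bijectively on them, and $\sum_{x\in U(\FF_q)}\tr(\varphi_x|\mathcal E)=\sum(-1)^i\tr(q^d\varphi^{-1}|H^i_{\mathrm{rig}}(U,\mathcal E^\vee))$, by \cite{ELS}, \cite{KeF}.
\item If $\mathcal E$ is absolutely irreducible, then a constant twist of $\mathcal E$ has determinant of finite order. This twist has weight zero, meaning that all its Frobenius eigenvalues at closed points do. It has an $\ell$-adic companion for every $\ell\neq p$. See \cite{Ab}, \cite{AE}, \cite{KeC}.
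\item If $\mathcal E$ has weight zero, then the sum of its Frobenius traces over $U(\FF_{q^m})$ is $q^{dm}\tr(\varphi^{-m}|H^0_{\mathrm{rig}}(U,\mathcal E^\vee))+o(q^{dm})$, by \cite{KeW}.
\item Let $d=1$, and $\mathcal E$ have weight zero. Then the Frobenius eigenvalues on the horizontal sections of $\mathcal E$ over the Robba ring of a boundary point have absolute value at most one, under every isomorphism $\overline{\QQ}_p\cong\mathbb{C}$. This is \cite[Theorem 10.8]{Cr}, whose quasi-unipotence hypothesis is automatic by the $p$-adic local monodromy theorem.
\end{enumerate}
\begin{defi}
A connection on a trivial bundle is solvable if, for every constant section $m$, we have $\limsup\|\nabla^\nu m/\nu!\|^{1/|\nu|}\leq1$ in the Gauss norm.
\end{defi}
By (I1), a module with a Frobenius structure is solvable.
\begin{teo}\label{teo isocrystal}
Let $k$ be admissible. Then $\KK_k$ has a Frobenius structure $\Phi$, and the resulting isocrystal on $\oV^{\reg}/W\times\oV^{*\reg}/W$ is geometrically irreducible. After rescaling $\Phi$, it has weight zero and has $\ell$-adic companions for all $\ell\neq p$.
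\end{teo}
\begin{proof}
Applying Theorem \ref{teo descent} to the successive Frobenius twists of $V$, we get $F_q^\sharp\KK_k\cong\KK_{qk}$. We compose this with Proposition \ref{prop shift} to obtain $\Phi$.

By solvability, the operator $P$ of Lemma \ref{lemma irreducible} has spectral radius at most one on $S_1\otimes\KK$. As $\pi^{-1}\nabla_\xi$ is the sum of $\diag(b_w)$ and an operator of degree $-1$ in $x$, the operator $P$ strictly lowers degrees. Hence, its spectral radius on $S_\rho\otimes\KK$ is at most $1/\rho$ for $\rho>1$. A non-zero sub-isocrystal is defined on a strict neighborhood, so it gives a submodule of $S_\rho\otimes\KK$ for some $\rho>1$. By the lemma, it has full rank. The last statement is (I3).
\end{proof}
We fix such a $\Phi$ from now on. Specializing one of the variables does not increase the Gauss norms of the derivatives in the other one. Thus, the modules $\KK_y$ and ${}_x\KK$ are solvable for all $|x|,|y|\leq1$.

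\section{The trace formula}
For the rest of the paper, $k$ is admissible and non-resonant. In this chapter, $M$ and $N$ are solvable elementary Dunkl modules. Frobenius structures have poles, so they do not act on $C^\bullet(M,N)$. We will replace it by a complex with the same cohomology which is built from local homomorphisms.

\subsection{Local structure of Dunkl modules}
Let $L$ be a flat. For a representation $\tau$ of $W_L$, let $\Delta(\tau)=\OX\otimes\tau$ be the standard module, with connection $d+\sum_{H\supset L}k_H|_\tau\dlog\alpha_H$. For $u\in L$, we define:
\begin{equation*}
r(u)=\min\bigl(1,\min_{H\not\supset L}|\alpha_H(u)|\bigr),\qquad\DD(u)=\{u+t\ :\ |t|<r(u)\}\subset V^{\an}.
\end{equation*}
\begin{prop}\label{prop local}
There is a matrix $G_M(u,t)$, analytic on $\{|t|<r(u)\}\subset L^{\an}\times V^{\an}$, such that $G_M(u,0)=1$, and $G_M(u,-)$ is a horizontal $W_L$-equivariant isomorphism $\Delta(M_0)\to M$ over $\DD(u)$.
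\end{prop}
\begin{proof}
Let $\mathcal F$ be the completion of $K(L)$ for the Gauss norm, $u$ be the generic point, and $\widehat M=\mathcal F[[t]]\otimes M_0$. Covariant differentiation along the Euler field centered at $u$ is the $W_L$-equivariant operator:
\begin{equation*}
\theta=\sum t_i\partial_{t_i}+z_L|_{M_0}+A(t)+\sum_{H\not\supset L}\frac{\alpha_H(t)}{\alpha_H(u)+\alpha_H(t)}\,k_H|_{M_0}.
\end{equation*}
Put $\mathcal C=\{c_\tau\}$. On the graded piece of degree $j$, the operator $\theta$ is semisimple with eigenvalues in $j+\mathcal C$. By non-resonance, the sum $M^0\subset\widehat M$ of the eigenspaces with eigenvalues in $\mathcal C$ maps isomorphically onto $M_0$. Let $G=\sum G_j$ be the inverse map, with $G_j$ of degree $j$ in $t$. The recursion which defines $G_j$ shows that it is a polynomial of degree $j$ in the entries of $A$ and the $1/\alpha_H(u)$.

The Dunkl operators of the group $W_L$ preserve $\widehat M$, and lower eigenvalues of $\theta$ by one. By non-resonance, they annihilate $M^0$. This says that $G$ is horizontal.

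It remains to estimate $G_j$. We have $\binom\theta j=\sum_{|\nu|=j}t^\nu\nabla^\nu/\nu!$, and the substitution $x=u+t$ preserves Gauss norms. By solvability and the Leibniz rule, the norm of $\binom\theta j$ on bounded power series grows subexponentially in $j$. By Vandermonde's identity, the same holds for $\binom{\theta-c'-1}j$ with $c'\in\mathcal C\subset\ZZ_p$. If $m\in M_0$ satisfies $z_Lm=cm$, then:
\begin{equation*}
Gm\equiv\prod_{c'\in\mathcal C}\binom{c-c'-1}j^{-1}\binom{\theta-c'-1}j\,m\pmod{(t)^{j+1}},
\end{equation*}
because this operator fixes $Gm$, and annihilates $(t)\widehat M/(t)^{j+1}\widehat M$. The number $d=c-c'$ lies in $\ZZ_{(p)}$, and is not a positive integer. Hence, the valuation of $\binom{d-1}j$ is at most $\max_{1\leq i\leq j}\operatorname{ord}_p(d-i)=O(\log j)$. It follows that $\|G_j\|$ grows subexponentially.

By Lemma \ref{lemma reciprocal}, we have $|G_j(u,t)|\leq\|G_j\|(|t|/r(u))^j$ at every point, so $G$ converges. Finally, $\det G$ solves a rank one equation without poles on $\DD(u)$, so it vanishes nowhere.
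\end{proof}
\begin{obs}\label{obs family}
The proof applies to $\KK$ with $y$ as a variable. Then $G_j$ is a polynomial of degree at most $j$ in $y$. The derivatives in $y$ commute with $\theta$, so they preserve $M^0$. Thus, if $|u|\leq1$ and $r(u)=1$, we get a horizontal equivariant decomposition:
\begin{equation*}
\KK\cong\bigoplus_{\tau\in\Irr(W_L)}\Delta(\tau)\boxtimes\Hom_{W_L}(\tau,{}_u\KK)\quad\text{over}\quad|x-u|\max(1,|y|)<1.
\end{equation*}
\end{obs}
\begin{Lemma}\label{lemma homs}
Let $f:\Delta(\tau)\to\Delta(\tau')[1/\delta]$ be a horizontal $W_L$-equivariant map over a polydisc centered on $L$. Then $f$ is a constant element of $\Hom_{W_L}(\tau,\tau')$.
\end{Lemma}
\begin{proof}
A pole of order $j>0$ along $H$ would give $H\supset L$ and $j=k_{H,\chi}-k_{H,\chi'}$ for some $\chi,\chi'$. Hence, $f$ has no poles. Its Taylor term of degree $j$ is annihilated by $j+\operatorname{ad}z_L$, so it vanishes for $j>0$.
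\end{proof}

\subsection{The sheaf of local homomorphisms}
For $x\in V^{\an}$, let $L(x)$ be the flat such that $|\alpha_H(x)|<1$ if and only if $H\supset L(x)$. Writing $x=u+t$ with $u\in L$ and $t\in L^\perp$, we define:
\begin{equation*}
]L[\,=\{x:L(x)=L\}=\{r(u)=1,\ |t|<1\},\qquad\mathcal U_L=\{|t|<r(u)\}.
\end{equation*}
The sets $]L[$ partition $V^{\an}$, and $\mathcal U_L$ is an open neighborhood of $]L[$. For $x'$ near $x$ we have $L(x')\subset L(x)$. On $\mathcal U_L$, consider the sub-bundle:
\begin{equation*}
E_L=\OX\cdot G_M\Hom_{W_L}(N_0,M_0)G_N^{-1}\subset\sHom(N,M).
\end{equation*}
It has the following properties:
\begin{enumerate}[label=(E\arabic*)]
\item Its fiber at a regular point $u+t$ consists of the values of the horizontal $W_L$-equivariant maps $N[1/\delta]\to M[1/\delta]$ over $\DD(u)$. Any smaller polydisc around $u$ which contains the point gives the same space. This is Lemma \ref{lemma homs}.
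\item The connection preserves $E_L$, has no poles on it, and is pulled back from $L$. Indeed, the displayed generators are horizontal along $L^\perp$. Their derivatives along $L$ are again equivariant and horizontal along $L^\perp$, so they are $\OX_L$-linear combinations of the generators.
\item If $L'\subset L$, then $E_{L'}\subset E_L$ near every point of $]L'[\,\cap\,\mathcal U_L$. At regular classical points of this set, the inclusion of fibers follows from (E1) by restriction. The identity theorem gives the claim.
\end{enumerate}
\begin{defi}
Let $\JJ=\JJ(M,N)$ be the sheaf on $V^{\an}$ whose sections are the families of germs $f_x\in(E_{L(x)}^\vee)_x$ which, near each point $x$, are obtained by restriction from a single section of $E_{L(x)}^\vee$.
\end{defi}
This is an equivariant $\OX$-module with a flat connection, and its restriction to $]L[$ is that of $E_L^\vee$. The trace pairing gives a surjection $\sHom(M,N)\to\JJ$. By (E1), $\JJ$ only depends on $M[1/\delta]$ and $N[1/\delta]$, since a meromorphic isomorphism between connections without poles is holomorphic. It is additive in $M$ and $N$, and its restriction to $X_1$ only depends on their restrictions to $X_\rho$, for any $\rho>1$.
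\begin{prop}\label{prop comparison}
For every $\rho\geq1$ we have $\Ext^i_\rho(M,N)\cong H^i(X_\rho,\JJ\otimes\Omega^\bullet)^W$.
\end{prop}
\begin{proof}
We have a surjection $C^\bullet(M,N)\to(\JJ\otimes\Omega^\bullet)^W$ of complexes of sheaves on the compact space $X_\rho/W$. The terms of the first one have no higher cohomology. By excision, it suffices to show that the kernel has no compactly supported cohomology on $(]L[\,\cap X_\rho)/W_L$, for each $L$.

Write $]L[\,\cap X_\rho=Z\times\{|t|<1\}$, where $Z\subset L^{\an}$ is affinoid and $t=(t_1,\dots,t_m)$. This is the increasing union of the sets $Z\times\{|t|<r\}$. Each of them is the complement of the affinoids $\{|t_i|=r\}$ in $Z\times\{|t|\leq r\}$. By Tate's acyclicity theorem and the usual \v{C}ech calculation, $H^i_c(Z\times\{|t|<1\},\OX)$ vanishes for $i\neq m$. For $i=m$ it is the module $\mathscr P$ of principal parts $\sum_{\nu_1,\dots,\nu_m>0}f_\nu t^{-\nu}$, whose coefficients are defined on a common neighborhood of $Z$ and decrease geometrically there.

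Use $G_M,G_N$ as trivializations, and let $\mathsf H\subset\Hom(M_0,N_0)$ be the sum of the non-trivial $W_L$-isotypic components. We need to show that the following complex is acyclic:
\begin{equation*}
\bigl(\mathsf H\otimes\mathscr P\otimes{\textstyle\bigwedge^\bullet}V^*\bigr)^{W_L}.
\end{equation*}
Give $t_i$ and $dt_i$ degree one, so that only degrees $-j\leq0$ occur. The part of degree zero consists of multiples of the invariant class $dt_1\cdots dt_m/t_1\cdots t_m$, so it vanishes because $\mathsf H^{W_L}=0$. The Lie derivative along $\sum t_i\partial_{t_i}$ is homotopic to zero, and acts in degree $-j$ by $-j+\operatorname{ad}z_L$. For $j>0$, this has an inverse of norm $O(j)$. Thus, the Lie derivative is invertible, and the complex is acyclic.
\end{proof}

\subsection{Proof of the trace formula}
Assume now that $M$ and $N$ have Frobenius structures. The map $F$ preserves each set $]L[\,\cap X_1$. Fix $r<1$, and consider the regular points $x=u+t$ such that $|t|\leq r$, $|u|\leq\rho$, and $r(u)\geq1/\rho$. If $\rho>1$ is close enough to one, then the polydisc attached to $F(x)$ in (E1) contains $B_q(x')$ for all regular $x'$ with $|x'-u|\leq r$. Let $f$ be a horizontal $W_L$-equivariant map $N\to M$ on that polydisc, and define:
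\begin{equation}\label{eq local Frobenius}
\varphi(f)=\Phi_M\circ F_q^\sharp(f)\circ\Phi_N^{-1}\quad\text{over}\quad|x'-u|\leq r.
\end{equation}
This map is horizontal and equivariant. It is meromorphic on $V^{\an}$ because $\beta_*\OX=\OX$. By (E1), its value at $x$ lies in $E_L$.

Thus, the Frobenius structure of $\sHom(N,M)$ sends $F_q^\sharp E_L$ into $E_L[1/\delta]$. By (E2), $E_L$ is trivial on the polydiscs involved, so $F_q^\sharp E_L=F^*E_L$. We get a horizontal meromorphic isomorphism between connections without poles, that is, an isomorphism:
\begin{equation*}
\varphi_L:F^*E_L\to E_L\quad\text{near}\quad]L[\,\cap X_1.
\end{equation*}
All the $\varphi_L$ are given by the same formula (\ref{eq local Frobenius}), so they are compatible with (E3). Their inverse transposes define a horizontal equivariant map $F^*\JJ\to\JJ$ over $X_1$. By Proposition \ref{prop comparison}, we obtain an endomorphism $\varphi$ of $\Ext^i(M,N)$.

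For $x\in(\oV/W)(\FF_q)$, choose a geometric point $\bar x$ of $\oV$ over it, and $w\in W$ with $wF(\bar x)=\bar x$. Let $W_x=W_L$ be the stabilizer of $\bar x$, and $u\in L$ be a lift of $\bar x$ over an unramified extension. We define $J_x(N,M)$ to be the space of horizontal $W_x$-equivariant maps $N\to M$ over the residue polydisc $\DD(u)$. Pullback along $w$, followed by (\ref{eq local Frobenius}), is an automorphism $\varphi_x$ of this space. It does not depend on $w$.
\begin{teo}\label{teo trace}
The spaces $\Ext^i(M,N)$ are finite-dimensional, $\varphi$ acts bijectively on them, and:
\begin{equation*}
\sum_{x\in(\oV/W)(\FF_q)}\tr\bigl(\varphi_x\mid J_x(N,M)\bigr)=\sum_i(-1)^i\tr\bigl(q^n\varphi^{-1}\mid\Ext^i(M,N)\bigr).
\end{equation*}
The same formula holds over $\FF_{q^m}$, with $q^n\varphi^{-1}$ replaced by its $m$-th power.
\end{teo}
\begin{proof}
Filter $X_1$ by the dimension of $L(x)$. The graded pieces of $R\Gamma(X_1,\JJ\otimes\Omega^\bullet)$ are sums of the complexes:
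\begin{equation*}
\mathscr C_L=R\Gamma_c(\,]L[\,\cap X_1,E_L^\vee\otimes\Omega^\bullet).
\end{equation*}
Let $L^\circ\subset\oV$ be the locus with stabilizer $W_L$. By (E2) and (I1), $E_L|_L$ is an overconvergent $F$-isocrystal on $L^\circ$. Let $\mathcal E$ be its pullback to the $n$-dimensional variety $L^\circ\times L^\perp$. On $]L[\,\cap X_1$ it agrees with $E_L$. So do the Frobenius maps, as they are horizontal and agree along $L$. The set $]L[\,\cap X_1$ is the open complement of the tube of $L^\circ\times(L^\perp\setminus0)$ in the compact tube of $L^\circ\times L^\perp$. Hence, there is a triangle:
\begin{equation*}
\mathscr C_L\to R\Gamma_{\mathrm{rig}}(L^\circ\times L^\perp,\mathcal E^\vee)\to R\Gamma_{\mathrm{rig}}(L^\circ\times(L^\perp\setminus0),\mathcal E^\vee).
\end{equation*}
By (I2), this gives the first two claims.

Let $\varphi_w$ be the endomorphism induced by $wF$, for $w\in W$. It permutes the $\mathscr C_L$, so only flats with $wL=L$ contribute to the Lefschetz number of $q^n\varphi_w^{-1}$. For such a flat, apply (I2) to both varieties in the triangle, with the $\FF_q$-structure given by $wF$. The contribution of $L$ is the sum of the Frobenius traces of $E_L$ at the fixed points of $wF$ in $L^\circ$. Therefore:
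\begin{equation*}
\sum_i(-1)^i\tr\bigl(q^n\varphi_w^{-1}\mid H^i(X_1,\JJ\otimes\Omega^\bullet)\bigr)=\sum_{wF(\bar x)=\bar x}\tr\bigl(\varphi_x\mid J_x(N,M)\bigr).
\end{equation*}
Now average over $w$. The left side becomes the trace on the invariants. On the right side, each $x$ arises from exactly $|W|$ pairs $(w,\bar x)$. The last claim follows by iterating the Frobenius structures.
\end{proof}

\subsection{A vanishing theorem}
For a geometric point $\bar y$ of $\oV^*$ with image $y$ in the quotient, choose a lift $u$ as above. For $\sigma\in\Irr(W_y)$, put $\KK_{y,\sigma}=\Hom_{W_y}(\sigma,\KK_u)$. This is a non-zero solvable elementary Dunkl module on $V$. We define the modules ${}_{x,\tau}\KK$ on $V^*$ in the same way.
\begin{prop}\label{prop vanishing}
If $y\neq y'$, then $\Ext^i(\KK_{y,\sigma},\KK_{y',\sigma'})=0$ for all $i$.
\end{prop}
\begin{proof}
Choose points $y_1,y_1'\in V^{*\reg}(K)$ in the residue polydiscs of $\bar y,\bar y'$. By Remark \ref{obs family}, our modules are direct summands of $\KK_{y_1}$ and $\KK_{y_1'}$ over a neighborhood of $X_1$. Put $\JJ=\JJ(\KK_{y_1},\KK_{y_1'})$. Sheaf cohomology commutes with decreasing intersections of compact sets. Hence, by Proposition \ref{prop comparison}, it suffices to show that $H^\bullet(X_\rho,\JJ\otimes\Omega^\bullet)^W=0$ for each $\rho>1$.

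Fix $\rho>1$. The parameters $q^mk$ are admissible and non-resonant. By Proposition \ref{prop shift}, replacing $k$ by $q^mk$ does not change $\JJ$. Thus, we may assume that $k$ is as small as we wish $p$-adically.

By Proposition \ref{prop comparison} and Lemma \ref{lemma complex}, we are calculating the Koszul cohomology of the operators $T_\xi-\pi\langle\xi,y_1\rangle$ on $\Gamma(X_\rho,\KK_{y_1'})$. Choose an integral $\xi$ such that all the numbers $c_w=\langle\xi,wy_1'-y_1\rangle$ are units. For $k=0$ the operator is $\partial_\xi+\pi\diag(c_w)$. On each polydisc of radius at least $\rho$, it has the inverse $\sum_j(-\partial_\xi)^j(\pi c_w)^{-j-1}$, of norm at most $\sup_j|j!|\rho^{-j}|\pi|^{-j-1}<\infty$. For general $k$ we add divided differences of norm at most $\max|k_H(s)|$. Hence, the operator is invertible for small $k$, and the Koszul complex is acyclic.
\end{proof}

\section{The Dunkl transform}
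In this chapter we extend the Frobenius traces of $\KK$ to the singular points, calculate their weights, and prove the Plancherel Theorem.

\subsection{Definition of the transform}
Let $x\in(\oV/W)(\FF_q)$, and choose $\bar x,w,u$ as before. For a solvable elementary module $M$, let $M_{x,\tau}$ be the space of horizontal equivariant maps $\Delta(\tau)\to M$ over $\DD(u)$. By Proposition \ref{prop local} and Lemma \ref{lemma homs}:
\begin{equation}\label{eq multiplicity}
M|_{\DD(u)}=\bigoplus_{\tau\in\Irr(W_x)}\Delta(\tau)\otimes M_{x,\tau},\qquad J_x(N,M)=\bigoplus_\tau\Hom(N_{x,\tau},M_{x,\tau}).
\end{equation}
\begin{Lemma}
There is a permutation $\tau\mapsto\tau^F$ of $\Irr(W_x)$, and horizontal equivariant isomorphisms $\Phi_\tau:F_q^\sharp w^*\Delta(\tau)[1/\delta]\to\Delta(\tau^F)[1/\delta]$ over $\DD(u)$. Each $\Phi_\tau$ is unique up to a scalar.
\end{Lemma}
\begin{proof}
Take $y_1\in V^{*\reg}(K)$ with $|y_1|\leq1$, and let $y_2$ be its image under a local lift of Frobenius. Then $\Phi$ identifies $F_q^\sharp\KK_{y_2}[1/\delta]$ with $\KK_{y_1}[1/\delta]$. Formula (\ref{eq local Frobenius}) gives an injective morphism of algebras $J_x(\KK_{y_2},\KK_{y_2})\to J_x(\KK_{y_1},\KK_{y_1})$. Both are isomorphic to $\operatorname{End}_{W_x}(K[W])$, so it is bijective. Thus, it permutes the simple factors, which are indexed by $\Irr(W_x)$, and preserves primitive idempotents. The images of these idempotents are the $\Delta(\tau)$. Uniqueness is Lemma \ref{lemma homs}.
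\end{proof}
Let $\Lambda$ be the set of pairs $(x,\tau)$ with $\tau^F=\tau$, and define $\Lambda^*$ likewise. We choose a $\Phi_\tau$ for each pair, taking the identity if the point is regular. If $M$ has a Frobenius structure, then $\Phi_M$ and $\Phi_\tau$ define an automorphism $\varphi$ of $M_{x,\tau}$, as in (\ref{eq local Frobenius}). The map $\varphi_x$ permutes the summands in (\ref{eq multiplicity}), so:
\begin{equation}\label{eq local trace}
\tr(\varphi_x\mid J_x(N,M))=\sum_{\tau=\tau^F}\tr(\varphi\mid M_{x,\tau})\tr(\varphi^{-1}\mid N_{x,\tau}).
\end{equation}

Next, let $(x,\tau)\in\Lambda$, and consider the decomposition of Remark \ref{obs family} over $\{|x-u|\leq|\pi|\}\times\{|y|\leq\rho\}$, with $\rho>1$ close to one. By Lemma \ref{lemma homs}, the restriction of $\Phi$ to the pullback of the summand $\Delta(\tau)\boxtimes{}_{x,\tau}\KK$ is the product of $\Phi_\tau$ with a Frobenius structure on ${}_{x,\tau}\KK$. In the same way, $\KK_{y,\sigma}$ has a Frobenius structure for $(y,\sigma)\in\Lambda^*$. There is an identification, compatible with $\varphi$:
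\begin{equation}\label{eq double}
({}_{x,\tau}\KK)_{y,\sigma}=(\KK_{y,\sigma})_{x,\tau}.
\end{equation}
Indeed, both sides are the space of horizontal equivariant maps $\Delta(\tau)\boxtimes\Delta(\sigma)\to\KK$ over a product of two polydiscs of radius $|\pi|$. Its dimension is at most $|W|$.
\begin{defi}
We let $\sK\bigl((x,\tau),(y,\sigma)\bigr)$ be the trace of $\varphi$ on the space $(\ref{eq double})$. The Dunkl transform over $\FF_q$ is the map $\mathbb{C}^{\Lambda^*}\to\mathbb{C}^\Lambda$ with matrix $q^{-n/2}\sK$, normalized as in Proposition \ref{prop weights} below.
\end{defi}
If $x$ and $y$ are regular, this is the Frobenius trace of the isocrystal of Theorem \ref{teo isocrystal}.

\subsection{Weights at the singular points}
\begin{Lemma}\label{lemma weights}
Assume that $M$ and $N$ have Frobenius structures, and have weight zero on $\oV^{\reg}/W$. Then all eigenvalues of $\varphi_x$ on $J_x(N,M)$ have weight zero.
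\end{Lemma}
\begin{proof}
After replacing $q$ by a power, we may assume that $w=1$, $u\in V$, and that some $\xi\in V$ has regular reduction. Restrict $\sHom(N,M)$ to the regular part of the line $z\mapsto u+z\xi$. For $0<|z|<1$ we have $u+z^q\xi\in B_q(u+z\xi)$. Hence, $J_x(N,M)$ embeds into the horizontal sections over the Robba ring at $z=0$, compatibly with Frobenius. By (I5), the eigenvalues of $\varphi_x$ have absolute value at most one under every isomorphism $\overline{\QQ}_p\cong\mathbb{C}$. The same holds for $J_x(M,N)$. By (\ref{eq multiplicity}), the pairing $(f,g)\mapsto\tr(fg)$ between these spaces is perfect. It is invariant under Frobenius, so all the absolute values are equal to one.
\end{proof}
\begin{prop}\label{prop weights}
The $\Phi_\tau$ and $\Phi_\sigma$ can be chosen so that all the isocrystals ${}_{x,\tau}\KK$ and $\KK_{y,\sigma}$ have weight zero. For any such choice, the eigenvalues of $\varphi$ on $(\ref{eq double})$ have weight zero.
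\end{prop}
\begin{proof}
Let $y,y'$ be regular closed points, and pass to a field over which both are rational. The modules $\KK_{y,\triv}$ and $\KK_{y',\triv}$ have weight zero by Theorem \ref{teo isocrystal}. Their multiplicity spaces at $(x,\tau)$ are the fibers of ${}_{x,\tau}\KK$ at $y$ and $y'$. By Lemma \ref{lemma weights} and (\ref{eq multiplicity}), every quotient of two Frobenius eigenvalues on these fibers has weight zero. Thus, it suffices to rescale $\Phi_\tau$ so that a single eigenvalue has weight zero. We do the same for $\Phi_\sigma$.

For the second claim, apply Lemma \ref{lemma weights} at the point $y$ of (\ref{eq double}), with $M={}_{x,\tau}\KK$ and $N={}_{x',\triv}\KK$ for a regular closed point $x'$. The space $N_{y,\sigma}$ is a fiber of $\KK_{y,\sigma}$, so it is non-zero and has weight zero. Hence, $M_{y,\sigma}$ has weight zero.
\end{proof}
Thus, $\sK$ is well-defined up to multiplying its rows and columns by scalars of absolute value one. Its entries are bounded by $|W|$, and the trace of $\varphi^{-1}$ on (\ref{eq double}) is the complex conjugate of the trace of $\varphi$.

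\subsection{The Plancherel Theorem}
\begin{teo}\label{teo Plancherel}
Let $k$ be admissible and non-resonant. Then $\sK\sK^*=q^n$ and $\sK^*\sK=q^n$, where $\sK^*$ is the conjugate transpose.
\end{teo}
\begin{proof}
Put $\Gamma=\sK\sK^*$ and $\Gamma'=\sK^*\sK$. By symmetry, it is enough to calculate $\Gamma$. By (\ref{eq local trace}) and Proposition \ref{prop weights}, its entries are:
\begin{equation}\label{eq Gram}
\Gamma\bigl((x,\tau),(x',\tau')\bigr)=\sum_{y\in(\oV^*/W)(\FF_q)}\tr\bigl(\varphi_y\mid J_y({}_{x',\tau'}\KK,{}_{x,\tau}\KK)\bigr).
\end{equation}
By Theorem \ref{teo trace} and Proposition \ref{prop vanishing}, these vanish for $x\neq x'$. Thus, $\Gamma$ is block diagonal, with a Hermitian block $\Gamma_x$ for each $x$. In the same way, $\Gamma'$ has blocks $\Gamma'_y$. We determine the blocks in three steps.

\emph{Step 1: $\Gamma'_y=q^n$ for regular $y$.} The functions $\prod_H(\phi^*\alpha_H/\alpha_H^q)^{k_{H,\triv}}$ identify $F_q^\sharp\Delta(\triv)$ with the trivial standard module for $qk$. Away from the hyperplanes, the invariant function $\prod_H\alpha_H^{(q-1)k_{H,\triv}}$ identifies the latter with $\Delta(\triv)$. Hence, $(0,\triv)\in\Lambda$. Let $v_0$ be the corresponding basis vector.

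We have ${}_{0,\tau}\KK=\Delta(\tau^*)$. For $\tau\neq\triv$, the complex $\Gamma(X_1,C^\bullet(\Delta(\triv),\Delta(\tau^*)))$ is acyclic. Indeed, it has no elements of degree zero, and in degree $j>0$ the Lie derivative along the Euler field has an inverse of norm $O(j)$. On the other hand, the diagonal entry of $\Gamma$ at $v_0$ is $|(\oV^*/W)(\FF_q)|=q^n$. By Theorem \ref{teo trace}, we get $\Gamma v_0=q^nv_0$, and so $\Gamma'\sK^*v_0=q^n\sK^*v_0$. As $\Delta(\triv)$ has rank one, $\sK^*v_0$ is non-zero at every regular $y$. The block $\Gamma'_y$ has size one, so it equals $q^n$.

\emph{Step 2: every eigenvalue $\lambda\neq q^n$ of $\Gamma_x$ satisfies $0\leq\lambda\leq Cq^{n-1}$, where $C$ only depends on $W$.} Let $v$ be a unit eigenvector of $\Gamma_x$, extended by zero. Then $\Gamma'\sK^*v=\lambda\sK^*v$. By Step 1, $\sK^*v$ vanishes at all regular $y$. There are $O(q^{n-1})$ singular points, and the entries of $\sK$ are bounded. Hence, $\lambda=\|\sK^*v\|^2=O(q^{n-1})$.

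\emph{Step 3: there are no such eigenvalues.} Fix $x$. For each $\tau\in\Irr(W_x)$, choose a normalized $\Phi_\tau$ over the smallest extension of $\FF_q$ whose Frobenius fixes $\tau$. Over larger fields we use its iterates. Let $\Gamma_x^{(m)}$ be the block of $x$ over $\FF_{q^m}$. By Step 2, each eigenvalue of $q^{-nm}\Gamma_x^{(m)}$ is either $1$ or $O(q^{-m})$.

Let $\mathsf H_{\tau,\tau'}$ be the space of morphisms of isocrystals ${}_{x,\tau}\KK\to{}_{x,\tau'}\KK$ over $\oV^{*\reg}/W$, disregarding Frobenius. The singular points contribute $O(q^{(n-1)m})$ to (\ref{eq Gram}). Thus, (I4) gives:
\begin{equation}\label{eq asymptotic}
q^{-nm}\Gamma_x^{(m)}(\tau,\tau')=\tr(\varphi^{-m}\mid\mathsf H_{\tau,\tau'})+o(1).
\end{equation}
The eigenvalues on the right have absolute value one. Choose a sequence $m\to\infty$ along which all $\tau$ are fixed, and all these eigenvalues tend to one. In the limit, we find that the matrix $h=(\dim\mathsf H_{\tau,\tau'})$ is Hermitian, with eigenvalues in $\{0,1\}$. Its diagonal entries are at least one. Comparing traces, $h$ is the identity.

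Therefore, $\mathsf H_{\tau,\tau'}$ vanishes for $\tau\neq\tau'$, and is spanned by the identity map for $\tau=\tau'$. Now (\ref{eq asymptotic}) shows that $q^{-nm}\Gamma_x^{(m)}$ is close to the identity for all large $m$. By Step 2, it is equal to the identity for all large $m$.

Finally, let $(x,\tau),(x,\tau')\in\Lambda$. By Theorem \ref{teo trace}, there are finitely many non-zero numbers $\lambda_i$ such that, for all $m\geq1$:
\begin{equation*}
\Gamma_x^{(m)}(\tau,\tau')-\delta_{\tau,\tau'}q^{nm}=\sum_i\pm\lambda_i^m.
\end{equation*}
Such a sum vanishes for all $m$ if it vanishes for large $m$. Taking $m=1$, we obtain $\Gamma_x=q^n$.
\end{proof}

\end{document}
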